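# Immersion-Closed Graph Properties Are Testable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every minor-closed property of bounded-degree graphs can be tested with a constant number of queries. We prove the same for every property closed under weak or strong immersions, and for every property defined by finitely many excluded subdivisions. Such properties may hold for expanders, and the case known previously was that of an excluded subdivision of a complete graph. For weak immersions we also remove the degree bound, provided that the tester can sample edges. On the negative side, we give a property closed under topological minors that requires linearly many queries.

## 1 Introduction

Benjamini, Schramm and Shapira [2] proved that every minor-closed property is testable in the bounded-degree model of Goldreich and Ron [9]. That is, a number of queries independent of the size of the graph distinguishes graphs with the property from graphs that are far from it. Later work reduced the number of queries [11, 14] and covered all properties of hyperfinite graphs [16]. These results rely on the fact that the graphs in question fall into bounded pieces once few edges are deleted.

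This fails for *topological minors* and *immersions*, the other two classical containment relations. A cubic expander contains $K_5$ in neither sense. Kawarabayashi and Yoshida [13] overcame the obstacle in one case, proving that the absence of a $K_t$-subdivision is testable. To our knowledge, the question has remained open for subdivisions of general graphs and for immersions. A general graph may need several different local structures, and a tester that sees each of them must decide whether they can be joined by paths too long to explore.

In this paper we settle both questions. Section 4 contains the testers, and Section 5 shows that the result for subdivisions does not extend to infinite families. Table 1 summarizes the results. Theorem 4.9 makes no assumption on the input graph, whereas the testers for unbounded degree in [5, 7] assume that it lies in a minor-closed class.

| *Property* | *Input graphs* | *Queries* |
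|---|---|---|
| closed under minors | bounded degree | constant [2] |
| no $K_t$-subdivision | bounded degree | constant [13] |
| finitely many excluded subdivisions | bounded degree | constant (Thm 4.4) |
| closed under strong immersions | bounded degree | constant (Thm 4.6) |
| closed under weak immersions | all, with edge samples | constant (Thm 4.9) |
| closed under topological minors | bounded degree | can be $\Omega(n)$ (Thm 5.1) |

*Table 1: Known and new bounds. The third row contains the first two.*

Our method shares the use of small edge cuts and types with the scheme that Ganian, Kim and Szeider [8] developed for algorithms on Wollan's tree-cut decompositions [19]. They cut a graph along small edge cuts and treat a few complex parts individually. The remaining parts fall into boundedly many types, and parts of one type are interchangeable. Only the number of parts of each type matters, and they handle these numbers by integer programming. We estimate such numbers by sampling.

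Our graphs have unbounded tree-cut width, so interchangeability needs a new justification. In Section 3 we show that, outside a hyperfinite portion of the graph, small parts lying in one bag can be connected in any prescribed way. This uses the splitting procedure of Kawarabayashi and Thorup [12], and routing through clique minors as in Grohe, Kawarabayashi, Marx and Wollan [10]. Combining hyperfiniteness with graph minor tools for testing goes back to [13].

## 2 Preliminaries

### 2.1 Basic Notation

Graphs are finite and simple unless stated otherwise, and $|G|$ is the number of vertices. For a vertex set $S$, let $N(S)$ be the set of its neighbors outside $S$, and let $N^x[S]$ be the set of vertices at distance at most $x$ from $S$. When degrees are bounded by $d\ge2$, we put $b(x)=d^{x+1}$, so that $|N^x[v]|\le b(x)$. Vertices may carry colors from a fixed finite set.

A *model* of $H$ in $G$ is a subgraph of $G$ that is a subdivision of $H$. A *weak immersion* of $H$ in $G$ maps the vertices of $H$ injectively to *branch vertices* of $G$, and the edges of $H$ to edge-disjoint paths between the corresponding branch vertices. It is *strong* if no path has a branch vertex in its interior. In all three notions, each branch vertex must have the color of the vertex it represents.

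### 2.2 Property Testing

A tester knows $n=|G|$ and may ask for the degree or the $i$-th neighbor of a vertex.

> **Testing $\mathcal P$**
> *Instance:* Query access to a graph $G$, and $\varepsilon\in(0,1]$.
> *Task:* With probability at least $2/3$, accept if $G\in\mathcal P$ and reject if $G$ is $\varepsilon$-far from $\mathcal P$.

In the *bounded-degree model*, $G$ has maximum degree at most $d$. It is $\varepsilon$-far if more than $\varepsilon dn$ edges must be changed to obtain a member of $\mathcal P$. In the *edge-sampling model*, $G$ is arbitrary, the threshold is $\varepsilon|E(G)|$, and the tester may also draw uniformly random edges. A property is *testable* if the number of queries can be bounded independently of $G$.

The *$R$-ball* of $v$ is the colored graph $G[N^R[v]]$ rooted at $v$. Let $\mu_R(G)$ be the distribution of its isomorphism class for a uniformly random $v$. We write $G\approx_{R,\delta}G'$ if $\|\mu_R(G)-\mu_R(G')\|_1\le\delta$. For bounded degree, constantly many queries estimate $\mu_R(G)$ to any fixed accuracy and confidence.

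### 2.3 Hyperfinite Graphs

A graph $G$ is *$(\eta,k)$-hyperfinite* if deleting at most $\eta|G|$ vertices leaves components with at most $k$ vertices each. Deleting edges instead, as in [2], changes $\eta$ by a factor of at most $d$.

**Fact 2.1** ([1]). *For all $t$ and $\eta>0$ there is $k$ such that every graph with no $K_t$-minor is $(\eta,k)$-hyperfinite.*

**Fact 2.2** ([2]). *For all $d$ and $\eta>0$ there is $\eta_0>0$ such that for every $k$ there are $R$ and $\delta>0$ with the following property. If $G$ and $G'$ have maximum degree at most $d$, $G$ is $(\eta_0,k)$-hyperfinite and $G\approx_{R,\delta}G'$, then $G'$ is $(\eta,k)$-hyperfinite.*

### 2.4 Cuts, Linkages and Immersions

A *separation* is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its order is $|A\cap B|$.

**Fact 2.3** ([17, Section 5]). *Let $Z\subseteq V(G)$, and fix a clique minor of $G$ with at least $2|Z|$ branch sets. Suppose that no separation $(A,B)$ of order less than $|Z|$ has $Z\subseteq A$ and a branch set disjoint from $A$. Then any disjoint pairs of vertices of $Z$ can be joined by disjoint paths that meet $Z$ only in their ends.*

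The next fact is the standard bound on important cuts.

**Fact 2.4** ([4, Section 8.2]). *Let $x\notin Y\subseteq V(G)$. Consider the connected vertex sets that contain $x$, avoid $Y$, and are left by at most $q$ edges. At most $4^q$ of them are maximal under inclusion.*

**Fact 2.5** ([18]). *Graphs are well-quasi-ordered by weak immersion, also when their vertices are colored from a fixed finite set.*

An immersion that preserves the degrees of branch vertices is strong. Coloring vertices by their degrees therefore shows that graphs of maximum degree at most $d$ are well-quasi-ordered by strong immersion. This consequence is known; see [15].

**Fact 2.6** ([6, 19]). *If $G$ has $h+1$ vertices of which no two are separated by fewer than $h^2$ edges, then $K_h$ is weakly immersed in $G$.*

## 3 Decompositions Along Small Edge Cuts

We first define the interchangeable parts.

**Definition.** Let $r<R$. An *$(r,R)$-gadget* with *center* $v$ is a pair $(L,Z)$ of disjoint subsets of $N^r[v]$ such that $N(L)\subseteq Z$, and there are $|Z|$ disjoint paths from $Z$ to vertices at distance at least $R$ from $v$. We call these *escape paths*.

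The following lemma says that escape paths, which can be seen locally, usually guarantee connections that cannot be seen locally.

**Lemma 3.1.** *For all positive integers $d\ge 2,z,r,\rho$ and all $\eta>0$ there is $R>r$ such that for every $t$ there is $k$ with the following property. Every graph $G$ of maximum degree at most $d$ has a partition of $V(G)$ into bags, and a set of vertices called deep, such that:*

(a) *After deleting the deep vertices and at most $\eta|G|$ others, all components have at most $k$ vertices.*

(b) *If $u$ is deep, then its bag contains $N^{\rho+r}[u]$ and has at least $t$ vertices.*

(c) *Let $P$ be a bag, and let $(L_j,Z_j)$ be at most $z$ many $(r,R)$-gadgets. Put $L=\bigcup L_j$ and $Z=\bigcup Z_j$. Suppose that $|Z|\le z$, that the centers are pairwise at distance more than $2R$, and that each center is within distance $\rho$ of a deep vertex of $P$. Then any disjoint pairs of vertices of $Z$ can be joined by disjoint paths in $G[P]-L$ that meet $Z$ only in their ends.*

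*Proof.* Put $q=dz$ and choose $s\ge2$ with
$$\frac{2q}{s}\,(1+2q4^q)\,b(\rho+r)\le\frac\eta2 .$$
Let $R=r+s+1$ and $T=t+s+2z+z\,b(r)$.

Start with the single bag $V(G)$. While some bag can be partitioned into two sets of at least $s$ vertices with at most $q$ edges between them, split it. There are at most $|G|/s$ splits. Hence at most $q|G|/s$ edges join different bags, and we call them *cut edges*.

A *pocket* is a connected subset of a bag that has fewer than $s$ vertices, sends at most $q$ edges to the rest of its bag, and contains an end of a cut edge. Each end of a cut edge is itself a pocket. A vertex is *deep* if its bag induces a graph with a $K_T$-minor and its distance from every pocket exceeds $\rho+r$. This gives (b).

*Proof of (a).* Let $x$ be an end of a cut edge and let $P$ be its bag. Apply Fact 2.4 in $G[P]$, where $Y$ consists of the vertices at distance at least $s$ from $x$. We obtain at most $4^q$ sets, which we call *hulls*, such that each pocket containing $x$ lies in one of them. Each hull has at most $b(s)$ vertices and is left by at most $q$ edges of $G[P]$.

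Do this for every $x$, and let $W$ consist of the ends of all cut edges and of all edges leaving hulls. Then $|W|\le(2q|G|/s)(1+2q4^q)$, so $N^{\rho+r}[W]$ has at most $\eta|G|/2$ vertices. Delete them.

Suppose that a remaining vertex $v$ is within distance $\rho+r$ of a pocket. A shortest path from $v$ to that pocket avoids $W$. Hence $v$ lies in a hull, and so does its component after the deletion. Every other remaining vertex that is not deep lies in a bag with no $K_T$-minor. No cut edge remains, so applying Fact 2.1 with $\eta/2$ to each such bag proves (a).

*Proof of (c).* By (b), $L\cup Z\subseteq P$. Since $|L|\le z\,b(r)$, the graph $G[P]-L$ has a clique minor with at least $s+2z$ branch sets. By Fact 2.3, it suffices to rule out a separation $(A,B)$ of $G[P]-L$ such that $Z\subseteq A$, the set $S=A\cap B$ is smaller than $Z$, and some branch set avoids $A$.

Suppose that one exists, and put $U=(A\setminus S)\cup L$. As $N(L)\subseteq Z$, all neighbors of $U$ in $P$ lie in $S$. So at most $q$ edges join $U$ to $P\setminus U$. Every branch set that avoids $S$ also avoids $A$, and hence $|P\setminus U|\ge s$. The bag $P$ was not split, so $|U|<s$.

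Let $U_j$ be the union of the components of $G[U]$ that meet $Z_j$, and put
$$S_j=(Z_j\cap S)\cup(N(U_j)\cap P)\subseteq S .$$
All vertices of $U_j\cup S_j$ are at distance less than $R$ from the $j$-th center. Thus the sets $S_j$ are disjoint, as are the sets $Z_j$. It follows that $|S_j|<|Z_j|$ for some $j$.

One escape path of this gadget avoids $S_j$. It starts in $U_j$ and ends outside $U_j$, so it leaves $U_j$ along a cut edge. Therefore some component of $G[U]$ that meets $Z_j$ is a pocket. This pocket is within distance $\rho+r$ of a deep vertex, a contradiction. ∎

## 4 Testing Algorithms

All our testers rest on the following theorem.

**Theorem 4.1.** *For every colored graph $H$, every $d\ge2$ and every $\varepsilon>0$ there are $R^*$, $n_0$ and $\delta>0$ with the following property. Let $G$ and $G'$ be colored graphs of maximum degree at most $d$, with $|G|\ge n_0$ and $G\approx_{R^*,\delta}G'$. If $G$ has no model of $H$, then some set of at most $\varepsilon|G'|$ vertices meets every model of $H$ in $G'$.*

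Its proof has three steps:

- **Types.** We cover the branch vertices of a model by gadgets, which come in boundedly many types.
- **Transfer.** After deleting few vertices of $G'$, we can rebuild in $G$ any remaining model whose components are large.
- **Inductive step.** We remove small components by induction on $H$.

### 4.1 Excluded Subdivisions

Fix $d$, the set of colors and $H$. Put $h=|H|$ and $z=dh$.

#### 4.1.1 Types

Given $r<R$, the *type* of a vertex $v$ is the isomorphism class of its $r$-ball together with the set of all $(r,R)$-gadgets centered at $v$. The type is determined by the $R$-ball of $v$. Crucially, the number of types has a bound $\nu(r)$ that does not depend on $R$.

A model with branch vertex set $B$ is *$(r,R)$-anchored* if the host graph has $(r,R)$-gadgets $(L_j,Z_j)$, with distinct centers in $B$, such that the sets $L_j\cup Z_j$ are disjoint, $B\subseteq\bigcup L_j$, and $\sum|Z_j|\le z$.

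**Lemma 4.2.** *For every function $R(\cdot)$ with $R(r)>r$ there are radii $r_0,\dots,r_z$ such that every model of $H$ in a graph of maximum degree at most $d$ is $(r_i,R(r_i))$-anchored for some $i$.*

*Proof.* Put $x_0=0$, $r_i=h\,b(x_i+1)$ and $x_{i+1}=R(r_i)$. Given a model in $G$ with branch vertex set $B$, let
$$\kappa_i=\min\{\,|N(L)| : B\subseteq L\subseteq N^{x_i}[B]\,\}.$$
Then $z\ge\kappa_0\ge\dots\ge\kappa_{z+1}\ge0$, so $\kappa_i=\kappa_{i+1}$ for some $i\le z$. Choose an inclusion-minimal $L$ attaining $\kappa_i$. Every component of $G[L]$ meets $B$, since any other component could be dropped.

Let $C_j$ be the components of $G[L\cup N(L)]$. Each has at most $r_i$ vertices and contains a vertex $v_j\in B$. Put $L_j=L\cap C_j$ and $Z_j=N(L)\cap C_j$. It remains to find escape paths for $(L_j,Z_j)$ with center $v_j$.

If they do not exist, Menger's theorem gives a set $S$ with $|S|<|Z_j|$ that meets all paths from $Z_j$ to vertices at distance at least $R(r_i)$ from $v_j$. Let $A$ be the set of vertices reachable from $Z_j\setminus S$ in $G-S$. Then
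$$B\subseteq L\cup A\subseteq N^{x_{i+1}}[B]\qquad\text{and}\qquad N(L\cup A)\subseteq(N(L)\setminus Z_j)\cup S .$$
Hence $\kappa_{i+1}<\kappa_i$, a contradiction. ∎

#### 4.1.2 Transfer

**Lemma 4.3.** *For all $r$ and $\varepsilon>0$ there are $R>r$, $k$, $R^*$ and $\delta>0$ as follows. If $G\approx_{R^*,\delta}G'$ and both graphs have maximum degree at most $d$, then there is $X\subseteq V(G')$ with $|X|\le\varepsilon|G'|$ and the following property. If $G'$ has an $(r,R)$-anchored model of $H$ that avoids $X$ and whose components all have more than $k$ vertices, then $G$ has a model of $H$.*

*Proof.* We choose the constants in the following order.

1. Put $\nu=\nu(r)$, $\eta=\varepsilon/(2b(r))$ and $\rho=\lceil\nu/\eta\rceil$.
2. Take $\eta_0$ from Fact 2.2 for $d$ and $\eta$, and put $\gamma=\eta_0/2^{\nu+1}$.
3. Take $R$ from Lemma 3.1 for $d,z,r,\rho$ and $\eta_0/2$.
4. Put $t=\lceil h\,b(2R+2\rho)/\gamma\rceil$, and take $k$ from Lemma 3.1.
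5. Take $R_1$ and $\delta$ from Fact 2.2 for this $k$, and put $R^*=R_1+\rho+R$.

Decompose $G$ by Lemma 3.1. The *signature* of a vertex of $G$ or $G'$ is the set of types that occur within distance $\rho$ of it. A signature is *frequent* if at least $\gamma|G|$ deep vertices of $G$ have it, and *rare* otherwise.

*Construction of $X$.* Let $G_0$ and $G_0'$ be the spanning subgraphs of $G$ and $G'$ formed by the edges whose two ends have rare signatures. At most $2^\nu\gamma|G|=\eta_0|G|/2$ deep vertices have a rare signature. By Lemma 3.1(a), $G_0$ is therefore $(\eta_0,k)$-hyperfinite.

Signatures are determined by $(\rho+R)$-balls, so $G_0\approx_{R_1,\delta}G_0'$. Fact 2.2 gives a set $X_1$ of at most $\eta|G'|$ vertices such that all components of $G_0'-X_1$ have at most $k$ vertices.

For each type $\tau$ occurring in $G'$, consider the distance from the set of vertices of type $\tau$. For some $i\in\{1,\dots,\rho\}$, at most $|G'|/\rho$ vertices have distance exactly $i$. Let $X_2$ be the union of one such layer for each $\tau$, so that $|X_2|\le\eta|G'|$. Then $X=N^r[X_1\cup X_2]$ has at most $\varepsilon|G'|$ vertices.

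Let $C$ be a component of $G'-(X_1\cup X_2)$ with more than $k$ vertices. By the choice of $X_1$, it contains a vertex with a frequent signature $\sigma_C$. If a type $\tau$ occurs in $C$, then all of $C$ is within distance $\rho$ of type $\tau$, because $C$ cannot cross the layer chosen for $\tau$. Hence
$$\text{every type that occurs in $C$ belongs to $\sigma_C$.}\tag{1}$$
By averaging, $G$ has a bag $P_C$ containing at least $\gamma|P_C|$ deep vertices of signature $\sigma_C$. By Lemma 3.1(b), their number is at least $\gamma t\ge h\,b(2R+2\rho)$.

*Copying the gadgets.* Let $M$ be a model as in the statement, anchored by gadgets $(L_j,Z_j)$ with centers $v_j$. There are at most $h$ of them. Since $v_j\notin X$, the set $N^r[v_j]$ lies in one component $C_j$ of $G'-(X_1\cup X_2)$. This component contains a component of $M$, so it has more than $k$ vertices.

Greedily choose deep vertices $u_j\in P_{C_j}$ of signature $\sigma_{C_j}$, pairwise at distance more than $2R+2\rho$. By (1), there is a vertex $w_j$ within distance $\rho$ of $u_j$ that has the same type as $v_j$. The isomorphism between their $r$-balls carries $(L_j,Z_j)$ to a gadget centered at $w_j$. This copy lies in $P_{C_j}$, and the centers $w_j$ are pairwise at distance more than $2R$.

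*Joining the copies.* Put $L=\bigcup L_j$ and $Z=\bigcup Z_j$. Every edge of $M$ with an end in $L$ lies inside one gadget, and we keep its copy. Since $L$ contains all branch vertices, the components of $M-L$ are paths with both ends in $Z$.

A path with one vertex has already been copied. The ends of the other paths form disjoint pairs in $Z$. The two ends of a path lie in the same component of $G'-(X_1\cup X_2)$, so their copies lie in the same bag. In each bag, apply Lemma 3.1(c) to all gadgets copied there and join the copied pairs. The copied vertices and edges, together with these paths, form a model of $H$ in $G$. ∎

#### 4.1.3 Inductive Step

*Proof of Theorem 4.1.* We use induction on the number of components of $H$. For the empty graph the statement is vacuous.

Lemma 4.3, applied with $\varepsilon/(z+2)$, defines a function $R(r)$. Take $r_0,\dots,r_z$ from Lemma 4.2, and let $k$ be the largest value that Lemma 4.3 gives for these radii. Choose $R^*\ge k$ and $\delta\le\varepsilon/(z+2)$ so that $(R^*,2\delta)$ suffices for these $z+1$ applications of Lemma 4.3, and for the theorem for each graph obtained from $H$ by deleting a component. There are two cases.

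Suppose first that some component $H_1$ of $H$ has a model in $G$ on a set $W$ of at most $k$ vertices. Then $G-W$ has no model of $H-V(H_1)$. Deleting $W$ changes at most $k\,b(R^*)$ balls of radius $R^*$. If $n_0$ is large, then $G-W\approx_{R^*,2\delta}G'$ and the induction hypothesis applies. It gives a small set meeting all models of $H-V(H_1)$ in $G'$, and hence all models of $H$.

Suppose now that no component of $H$ has a model in $G$ with at most $k$ vertices. Membership in such a model is determined by the $k$-ball of a vertex. So at most $\delta|G'|$ vertices of $G'$ lie in one. Let $X$ consist of these vertices and of the $z+1$ sets given by Lemma 4.3. Then $|X|\le\varepsilon|G'|$.

A model of $H$ avoiding $X$ has only components with more than $k$ vertices. By Lemma 4.2 it is $(r_i,R(r_i))$-anchored for some $i$. Lemma 4.3 then gives a model of $H$ in $G$, a contradiction. ∎

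**Theorem 4.4.** *For every finite family $\mathcal F$ of graphs, the property of containing no subdivision of a member of $\mathcal F$ is testable in the bounded-degree model.*

*Proof.* Choose $R^*,n_0,\delta$ that satisfy Theorem 4.1 for every $H\in\mathcal F$, with $\varepsilon/(2|\mathcal F|)$ in place of $\varepsilon$. Let $h$ be the largest order of a member of $\mathcal F$, and assume $n_0\ge2h/\varepsilon$.

If the input $G'$ has $n<n_0$ vertices, read all of it. Otherwise estimate $\mu_{R^*}(G')$ to within $\delta/2$. Accept if the estimate is within $\delta/2$ of $\mu_{R^*}(G)$ for some graph $G$ that has the property, maximum degree at most $d$, and at least $n_0$ vertices. The estimate takes finitely many values, so this rule is a fixed finite table.

Assume that the estimate is accurate. If $G'$ has the property, then it is accepted. Conversely, if $G'$ is accepted, then a set $X$ of at most $\varepsilon n/2$ vertices meets all models of members of $\mathcal F$. Take a set $Y$ of $h$ further vertices, and delete the at most $\varepsilon dn$ edges incident with $X\cup Y$.

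A model in the resulting graph could meet $X\cup Y$ only in its isolated vertices. Moving all its isolated vertices into $Y$ would give a model avoiding $X$. So the resulting graph has the property, and $G'$ is not $\varepsilon$-far. ∎

### 4.2 Immersions in Graphs of Bounded Degree

We reduce immersions to colored models. The weak case adapts the reduction in [10].

**Lemma 4.5.** *Theorem 4.1 remains true with weak immersions, or with strong immersions, in place of models.*

*Proof.* We may assume that $H$ has maximum degree at most $d$. From $G$ we construct a graph $\widehat G$ of maximum degree at most $2d$. Each vertex $v$ becomes a *hub* with the color of $v$, adjacent to $d$ *copies* of $v$. Each edge $uv$ becomes a vertex adjacent to all copies of $u$ and $v$. All vertices other than hubs receive a new color $*$.

A weak immersion of $H$ in $G$ has at most $d$ paths at any vertex. Giving them distinct copies yields a model of $H$ in $\widehat G$. Conversely, the paths of such a model project to edge-disjoint walks, and hence yield a weak immersion.

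For strong immersions, obtain $H^+$ from $H$ by attaching leaves of color $*$ until every vertex of $H$ has degree $d$. A strong immersion of $H$ gives a model of $H^+$ in $\widehat G$, with unused copies serving as the leaves. Conversely, in a model of $H^+$, the $d$ paths leaving a branch hub occupy all $d$ adjacent copies. No other path can use these copies, so the projected immersion is strong.

Assign each hub and copy to its vertex of $G$, and assign each edge vertex with weight $1/2$ to each end. Every $v$ receives a total weight between $1$ and $2d+1$. The $R$-balls of the vertices assigned to $v$ are determined by the $(R+2)$-ball of $v$. Therefore
$$G\approx_{R+2,\delta}G'\quad\text{implies}\quad\widehat G\approx_{R,\,2(2d+1)\delta}\widehat{G'}.$$
Apply Theorem 4.1 to these graphs, with $\varepsilon/(4d+2)$ in place of $\varepsilon$. Replace each vertex of the resulting set by the one or two vertices of $G'$ to which it is assigned. This gives at most $\varepsilon|G'|$ vertices that meet every immersion of $H$ of the kind considered. ∎

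**Theorem 4.6.** *Every property closed under strong immersions is testable in the bounded-degree model. In particular, so is every property closed under weak immersions.*

*Proof.* By the remark after Fact 2.5, on graphs of maximum degree at most $d$ the property is defined by finitely many excluded strong immersions. Repeat the proof of Theorem 4.4 using Lemma 4.5. ∎

### 4.3 Immersions in General Graphs

We now work in the edge-sampling model. Put $m=|E(G)|$, and call a graph *$H$-free* if $H$ is not weakly immersed in it. We first treat graphs with few vertices of large degree, and then reduce the general case to this one.

#### 4.3.1 Few Vertices of Large Degree

**Lemma 4.7.** *Fix $a$, $D$ and a graph $H$ without isolated vertices. Then $H$-freeness is testable on graphs $Q$ given with a set $A$ of at most $a$ vertices outside which all degrees are at most $D$. The tester only draws random edges and lists the neighbors of vertices outside $A$. It need not know the size of $Q$.*

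*Proof.* Obtain $Q^\circ$ by discarding isolated vertices and splitting the $i$-th vertex of $A$ into leaves of color $i$, one for each incident edge. All other vertices receive color $0$.

Consider the colored graphs $J$ with at most $(a+1)|E(H)|$ edges and no isolated vertices, in which all vertices of nonzero color are leaves. Let $\mathcal J$ consist of those $J$ for which identifying the leaves of each nonzero color gives a multigraph that weakly immerses $H$.

Then $Q$ is $H$-free if and only if $Q^\circ$ is $J$-free for all $J\in\mathcal J$. Indeed, cutting the paths of an immersion of $H$ at the vertices of $A$ gives an immersion of some $J\in\mathcal J$ in $Q^\circ$. The converse follows from the transitivity of weak immersion.

Apply Lemma 4.5 to all $J\in\mathcal J$ with $\varepsilon/(2D|\mathcal J|)$, obtaining common values $R^*,n_0,\delta$. Draw enough edges to see, with high probability, either all edges of $Q$ or more than $Dn_0$ distinct ones. If at most $Dn_0$ are seen, decide on the sampled graph.

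Otherwise $|Q^\circ|\ge n_0$. We obtain a uniform vertex of $Q^\circ$ by taking a random end of a random edge and keeping it with probability inverse to its degree in $Q^\circ$. So we can estimate $\mu_{R^*}(Q^\circ)$ and decide as in Theorem 4.4. If the estimate is accurate, then an $H$-free graph is accepted, and an accepted graph can be made $H$-free by deleting at most $\varepsilon|Q^\circ|/2\le\varepsilon|E(Q)|$ edges. ∎

#### 4.3.2 A Local Decomposition

Graphs that exclude an immersion have tree-cut decompositions with few vertices of large degree in each bag [19]. The next lemma computes a substitute for these bags locally, in the spirit of partition oracles [11].

The *volume* $\operatorname{vol}(S)$ of a vertex set or subgraph is the sum of the degrees in $G$ of its vertices. For the outer part below, we instead set the volume to $2m$.

**Lemma 4.8.** *For all $h$ and $\eta>0$ there are $D^*$, $c>0$ and a random choice of disjoint induced subgraphs of $G$, called parts, with the following properties. One part is called outer and the others inner.*

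(a) *Each part has at most $h$ designated vertices. Its other vertices have degree at most $D^*$.*

(b) *If $G$ is $K_h$-free, then the expected number of edges lying in no part is at most $\eta m$.*

(c) *The part containing a given vertex, if any, and its designated vertices can be identified with a constant expected number of queries.*

(d) *For an identified part $Q$, a trial of constant expected cost either fails or returns a uniform edge of $Q$. It succeeds with probability at least $c|E(Q)|/\operatorname{vol}(Q)$.*

*Proof.* Put $\rho=\lceil6/\eta\rceil$ and $p=\lceil8h/\eta\rceil$. Choose $2=D_0<\dots<D_\rho=D^*$ so that each $\beta_i=6h^2D_i^{\rho+2}/D_{i+1}$ satisfies $(1+2hp^h)\beta_i\le\eta/4$.

Pick $i,j\in\{0,\dots,\rho-1\}$ independently and uniformly, and write $D=D_i$ and $\beta=\beta_i$. A vertex is *light* if its degree is at most $D$, and *heavy* if its degree exceeds $D_{i+1}$. Discard all other vertices. In what remains, let $\ell(v)$ be the distance from $v$ to the heavy vertices.

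The vertices with $\ell(v)>j$ form the outer part. Each light vertex with $\ell(v)\le j$ points to its neighbor of least identifier among those with smaller $\ell$. The pointers form trees rooted at the heavy vertices, which we call *cells*. Write $\operatorname{vol}(x)$ for the volume of the cell of $x$, and $w(x,y)$ for the number of edges between the cells of distinct $x$ and $y$.

Each heavy vertex draws $p$ independent uniform oriented edges with tail in its cell. Two heavy vertices are *linked* if each drew an edge into the cell of the other. Every component of the link graph with at most $h$ vertices defines an inner part, induced by the union of its cells. Designating the heavy vertices gives (a).

*Proof of (b).* In expectation, at most $2m/\rho$ edges meet discarded vertices, and at most $m/\rho$ edges join levels $j$ and $j+1$. Together these are at most $\eta m/2$.

While a component of $G$ has more than $h$ heavy vertices, Fact 2.6 lets us separate two of them by deleting fewer than $h^2$ edges. There are at most $2m/D_{i+1}$ heavy vertices, so this process deletes a set $F$ of at most $2h^2m/D_{i+1}$ edges. Call heavy vertices *related* if they lie in the same component of $G-F$. Each class has at most $h$ members.

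An edge between the cells of unrelated vertices either lies in $F$, or has an end joined to an end of an edge of $F$ by a path of light vertices of length less than $\rho$. There are at most $3D^{\rho+2}|F|\le\beta m$ such edges.

For related $x,y$ with $w=w(x,y)$, the expected number of edges lost because they are not linked is at most
$$w\,e^{-pw/\operatorname{vol}(x)}+w\,e^{-pw/\operatorname{vol}(y)}\le\frac{\operatorname{vol}(x)+\operatorname{vol}(y)}{p}.$$
Over all related pairs, this sums to at most $2hm/p\le\eta m/4$.

Finally, suppose that $x_0$ lies in a component of the link graph with more than $h$ vertices. Then some link path $x_0,\dots,x_l$ with $l\le h$ has $x_{l-1}$ and $x_l$ unrelated. Draws at distinct vertices are independent, so the expected total volume of such $x_0$ is at most
$$\sum_{l=1}^h\ \sum_{x_0,\dots,x_l}\operatorname{vol}(x_0)\prod_{a<l}\frac{p\,w(x_a,x_{a+1})}{\operatorname{vol}(x_a)}\ \le\ 2hp^h\beta m .$$
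The inner sum is over sequences of distinct heavy vertices whose last two are unrelated. The bound follows by summing out $x_0,x_1,\dots$ in turn, using $\sum_xw(x,y)\le\operatorname{vol}(y)$. Adding all the losses proves (b).

*Proof of (c) and (d).* The cell of a vertex is found by a search of bounded depth through light vertices. An oriented edge with tail in the cell of $x$ is encoded by the neighbor indices along the tree path from $x$ to its tail, followed by its own index. After padding with zeros, this is a string in
$$\{1,\dots,\deg x\}\times\{0,\dots,D\}^{\rho-1}.$$
Constantly many queries check whether a string is such a code, and at least $\deg x$ strings are codes. Rejection sampling therefore implements the draws at constant expected cost. We make the draws of a heavy vertex when first needed and store them. Exploring the link graph until it is exhausted or $h+1$ vertices are found gives (c).

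For an inner part $Q$, pick one of its heavy vertices with probability proportional to its degree, and then a uniform string. Succeed if the string encodes an edge of $Q$. All edges of $Q$ are equally likely, and (d) holds with $c=(D^*+1)^{-\rho}$. For the outer part, draw an edge of $G$ and check whether it belongs to the part. ∎

#### 4.3.3 The Tester

**Theorem 4.9.** *Every property closed under weak immersions is testable in the edge-sampling model.*

*Proof.* By Fact 2.5, the property is defined by a finite family $\mathcal F$ of excluded immersions. A graph that is $\varepsilon$-far from it is $(\varepsilon/|\mathcal F|)$-far from $H$-free for some $H\in\mathcal F$. So it suffices to test $H$-freeness. We may assume $n\ge|H|$. Isolated vertices of $H$ are then irrelevant, and we remove them. If nothing remains, the tester always rejects.

Put $h=|H|$ and $\varepsilon'=\varepsilon/(16\cdot2^{2^h})$. A *share* is a nonempty union of components of $H$. Apply Lemma 4.8 with $\eta=\varepsilon/100$, and proceed as follows.

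1. Estimate the fraction of edges lying in no part, distinguishing at most $\varepsilon/4$ from at least $\varepsilon/2$. Reject in the latter case.
2. Draw a sufficiently large constant number of random edges, and a random end of each. Select the inner parts containing these ends, and also the outer part.
3. For each selected part $Q$ and each share $J$, run Lemma 4.7 with distance $\varepsilon'$. Declare $J$ *present* in $Q$ if that tester rejects. If a large constant number of trials does not supply enough edges of $Q$, make no declaration.
4. Reject if $H$ can be partitioned into shares declared present in distinct parts. Otherwise accept.

There are constantly many estimates and calls, so by repetition we may assume that all are correct with high probability.

Suppose that $G$ is $H$-free. By Lemma 4.8(b) and Markov's inequality, with probability at least $0.96$ at most $\varepsilon m/4$ edges lie in no part. The parts are disjoint, so step 4 does not reject either.

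Suppose that $G$ is $\varepsilon$-far. We may assume that at most $\varepsilon m/2$ edges lie in no part. The *profile* of a part $Q$ is the set of shares $J$ for which more than $\varepsilon'\operatorname{vol}(Q)$ deletions are needed to make $Q$ $J$-free. If $J$ is in the profile, then $Q$ is $\varepsilon'$-far from $J$-free and each trial succeeds with probability at least $c\varepsilon'$. So, with high probability, every share in the profile of a selected part is declared present there.

There are at most $2^{2^h}$ profiles. As long as the unselected inner parts of one profile have volume more than $2\varepsilon'm$, each draw in step 2 selects a new one with probability at least $\varepsilon'$. Hence, with high probability, each profile either has at least $h$ selected inner parts, or has unselected inner parts of total volume at most $2\varepsilon'm$.

Now delete the following edges from $G$:

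- all edges lying in no part;
- for each part $Q$ and each share $J$ outside its profile, at most $\varepsilon'\operatorname{vol}(Q)$ edges whose removal makes $Q$ $J$-free;
- all edges of unselected inner parts whose profile has fewer than $h$ selected inner parts.

The parts have total volume at most $4m$, so we delete at most $\varepsilon m/2+\varepsilon m/4+\varepsilon m/16<\varepsilon m$ edges. An immersion of $H$ survives. It distributes $H$ over at most $h$ parts, each of which receives a share from its profile. Any unselected part used here has a profile with at least $h$ selected inner parts. We can therefore replace the parts used by distinct selected parts with the same profiles, and step 4 rejects.

The expected number of queries is constant. Stopping at a large multiple of it adds only a small probability of error. ∎

## 5 Lower Bounds

Theorem 4.6 covers all properties closed under immersions, while Theorem 4.4 requires a finite family. This restriction is necessary.

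**Theorem 5.1.** *There are $d$, $\varepsilon>0$ and a property closed under topological minors whose testing in the bounded-degree model requires $\Omega(n)$ queries.*

*Proof.* Bogdanov, Obata and Trevisan [3] proved that, for some $d_0\ge3$ and $\varepsilon_0>0$, testing $3$-colorability with degree bound $d_0$ and distance $\varepsilon_0$ requires $\Omega(n)$ queries. We reduce from this problem.

Let $F^+$ arise from a graph $F$ by replacing each edge with $d_0+1$ paths of length two. Let $\mathcal P$ consist of the graphs that contain no subdivision of $J^+$ for any graph $J$ that is not $3$-colorable. This property is closed under topological minors.

Let $F$ have $n$ vertices and maximum degree at most $d_0$. Two vertices of $F^+$ are joined by $d_0+1$ internally disjoint paths only if they are adjacent vertices of $F$. Hence, if $F^+$ contains a subdivision of $J^+$, then $J$ without its isolated vertices is a subgraph of $F$. In particular, $F^+\in\mathcal P$ whenever $F$ is $3$-colorable.

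Conversely, suppose that changing $x$ edges of $F^+$ gives a member of $\mathcal P$. The edges of $F$ whose paths all survive form a $3$-colorable graph. So $x>\varepsilon_0d_0n$ if $F$ is $\varepsilon_0$-far from $3$-colorable.

To simulate queries, reserve $d_0+1$ new vertices for each of the $d_0n$ adjacency slots of $F$. Each edge uses the slot at its end with smaller identifier, and unused vertices stay isolated. This affects neither argument above. The graph has $\Theta(n)$ vertices and maximum degree at most $d_0(d_0+1)$, and each query to it needs $O(d_0)$ queries to $F$. ∎

## 6 Concluding Notes

We have extended the testability of minor-closed properties to immersions and to finitely many excluded subdivisions. Our testers have two-sided error. This is unavoidable, since even being a forest requires $\Omega(\sqrt n)$ queries with one-sided error [9].

The constants are very large, because Lemma 4.2 iterates a rapidly growing function about $d|H|$ times. We do not know whether a number of queries polynomial in $1/\varepsilon$ suffices, as it does for minor-closed properties [14]. We also leave open whether Theorem 4.9 holds for strong immersions, for which Fact 2.6 fails.
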